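\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\calB}{\mathcal B}\newcommand{\calC}{\mathcal C}\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}\newcommand{\calS}{\mathcal S}\newcommand{\calE}{\mathcal E}
\newcommand{\ol}{\overline}\newcommand{\eps}{\varepsilon}
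\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\supp}{supp}

\title{Localisation on the surface of a topological superconductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral type of disordered surfaces of three-dimensional superconductors in class CI. For any periodic, finite range, gapped bulk and for two families of independent surface disorder, which may be arbitrarily weak, the spectrum in the bulk gap is almost surely pure point and every non-zero energy is dynamically localised. If the bulk index is non-zero, then zero is the only delocalised energy and the localisation length diverges there. Hence the index does not protect the spectrum-wide quantum criticality that has been proposed for these surfaces, even when the disorder keeps the lattice symmetries on average. The same proof localises all surface states of insulators with even time-reversal symmetry.
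\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
The periodic table assigns an index to a gapped free-fermion Hamiltonian. Bourne, Carey and Rennie \cite{BCR} realised each of its entries as a Kasparov product. Their construction admits disorder as long as a spectral gap remains, and they leave localisation in the real symmetry classes as an open problem. The problem matters most at the boundary, because the physical content of the table is that the boundary of a non-trivial phase escapes Anderson localisation \cite{SRFL}. Index theory shows that something escapes, but it does not say how much.

We answer this question for three-dimensional superconductors with time-reversal and spin rotation symmetry, which form class CI. Two incompatible answers have been proposed. At non-zero energy the surface has only an even time-reversal symmetry, so scaling theory \cite{AALR} predicts localisation. Numerical work instead found critical states over a whole range of energies \cite{GLF}. This `spectrum-wide quantum criticality' has been put forward as the mechanism that protects the surfaces of topological superconductors \cite{KF}.

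Our main result, Theorem \ref{thm:main}, says that for the disorder specified there the index protects exactly one energy. The spectrum in the bulk gap is pure point and all non-zero energies are dynamically localised, however weak the disorder and however large the index. If the index is non-zero, the localisation length diverges at zero energy.

We treat two kinds of disorder. In the first, the surface is weakly coupled to a layer of impurity levels. The second adds no orbitals and consists of random blocks on large surface cells, with a law from a family that is dense among all absolutely continuous laws. We do not treat the continuum Dirac operator with only a random $SU(2)$ vector potential, which is the model simulated in \cite{GLF}. Our theorem shows that any criticality of that model at non-zero energy is not a consequence of the bulk phase.

\subsection{Outline of the paper}
Section \ref{sec:review} reviews the symmetry class and earlier work. The new results are in Section \ref{sec:surface}. There we turn the surface at a non-zero energy into a network of reflectors, prove that its conductivity tends to zero at a definite rate as an auxiliary absorption is removed, and deduce localisation. The index enters only in Section \ref{sec:zero}. Section \ref{sec:app} gives applications. Appendix \ref{app:msa} contains the multiscale analysis, and Appendix \ref{app:smooth} proves a regularity property of the disorder.

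\section{Review}\label{sec:review}
\subsection{Motivating example: a singlet superconductor}\label{sec:example}
Let $\sigma_i$ and $\tau_i$ be Pauli matrices acting on an orbital index and on the particle-hole index. Let $q$ be the operator on $\ell^2(\Z^3;\C^2)$ with symbol
$$
q(k)=(\cos k_1+\cos k_2+\cos k_3-2)+i(\cos k_1-\cos k_2)\sigma_1+i\sin k_3\,\sigma_2+i\sin k_1\sin k_2\,\sigma_3 .
$$
Since $q(k)^T=q(-k)$, the position space matrix of $q$ is symmetric. Taking real and imaginary parts entrywise, we obtain the real symmetric Hamiltonian
\begin{equation}\label{eq:bdg}
H_b=\mathrm{Re}\,q\otimes\tau_3+\mathrm{Im}\,q\otimes\tau_1 .
\end{equation}
Each $q(k)$ is a positive multiple of a matrix in $SU(2)$, so $H_b$ has a gap at zero. The only preimage of $1\in SU(2)$ is $k=0$, where the local degree has modulus $2$. A lattice model of this phase was first given in \cite{SRL}.

\subsection{Symmetries and invariants}
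We say that an operator is \emph{of class CI} if it is real symmetric and anti-commutes with $\Gamma=\tau_2$. These are the operators \eqref{eq:bdg} with $q$ complex symmetric. Time-reversal is complex conjugation and is even. Its product with $\Gamma$ is an odd charge-conjugation. This is the row $C\ell_{7,0}$ of \cite[Table 2]{BCR}, whose pairing in three dimensions lies in $KO_4(\R)$. We represent the index by the winding number $\nu\in2\Z$ of the map $k\mapsto q(k)$ on $\T^3$.

\subsection{Contributions in the literature}
\subsubsection*{Boundary invariants (Prodan--Schulz-Baldes and others)}
The bulk-edge correspondence in real $K$-theory is proved in \cite{BKR,Kubota}. For chiral systems, Prodan and Schulz-Baldes \cite{PSB} identify $\nu$ with a boundary Chern number and deduce that the Aizenman--Molchanov bound fails at zero energy. Section \ref{sec:zero} is a variant of their argument. None of these results determines the spectral type of the surface.

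\subsubsection*{Spectrum-wide criticality (Foster et al., Altland et al.)}
The proposal was made for class CI in \cite{GLF} and for class AIII in \cite{SKF}, and is surveyed in \cite{KF}. Altland et al.\ \cite{Altland} showed that outside the Wigner--Dyson classes the surface states can be detached from the bulk and localised by suitable perturbations. The recent review \cite{Review} reports that they can nevertheless stay critical when the disorder has a statistical symmetry. Theorem \ref{thm:main} needs no detaching perturbation and allows such symmetries.

\subsubsection*{Localisation in two dimensions (OpenAI)}
The closest mathematical work is the preprint \cite{OAI}, which proves pure point spectrum for the Anderson model on $\Z^2$ with uniformly distributed potential at every disorder strength. Our strategy comes from there. It consists of attaching absorbing leads, using the decrease of a Dirichlet energy when a lead is closed at random, adapting the voltages to the disorder, and combining a logarithmic test function with an analytic function of the scattering matrix.

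The theorem of \cite{OAI} does not apply here, and we use none of its statements. Its leads come from rank-one changes of the potential, whereas class CI has no non-zero semidefinite perturbation at all. Our system is also a half-space. We obtain leads from resonances inside a surface cell (Lemma \ref{lem:smooth}). Lemma \ref{lem:det} is our form of the analytic step, and it gives a rate of decay for the conductivity. A monotone determinant (Lemma \ref{lem:super}) converts that rate into the input for a multiscale analysis.

\section{Surface theory}\label{sec:surface}
\subsection{Disordered surfaces}
\begin{assumption}\label{ass}
The bulk Hamiltonian $H_b$ acts on $\ell^2(\Z^3;\fc)$ with $\fc=\C^m\otimes\C^2$. It is translation invariant, of finite range and of class CI, and it has no spectrum in $(-\Delta,\Delta)$.
\end{assumption}

An \emph{orbital} is one of the $m$ copies of $\C^2$. We write $|x|$ for the supremum norm and $|x|_2$ for the Euclidean norm. After enlarging the unit cell, $H_b$ has range one. Let $H_+$ be its restriction to $\Z^2\times\{0,1,\dots\}$, and call layer $0$ the top layer.

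At each $x\in\Z^2$ we place a random matrix $h_x$ of class CI on a space $\fb\oplus\fa$. The $h_x$ are independent and identically distributed, and we write
$$
h=\begin{pmatrix}h_\fb&B^T\\ B&h_\fa\end{pmatrix}.
$$

\begin{defn}\label{def:models}
\emph{Model A (impurity levels).} Fix $\lambda>0$ and let $\fb$ be the top cell $\fc$. Each of its orbitals receives a potential $v\tau_3$. It is also joined, by hoppings $\sqrt{s_\pm}\,\tau_3$, to two new orbitals with on-site terms $\pm\eps_\pm\tau_3$. The new orbitals span $\fa$. All the variables $v,s_\pm,\eps_\pm$ are independent. They have fixed densities in $C^\infty(\R)$ that are positive exactly on $(-\lambda,\lambda)$, $(0,\lambda^2)$ and $(0,\Delta)$ respectively. Put $h^0=0$.

\emph{Model B (no new orbitals).} Split the top cell as $\fc=\fb\oplus\fa$, where $\fa$ is spanned by orbitals with no hopping out of their cell. Take the cell so large that $\dim\fa\ge4\dim\fb$. Let $h^0$ be the block of $H_b$ within one cell. Call $h$ \emph{non-degenerate} if $B$ is injective and $\Ker B^T$ contains no eigenvector of $h_\fa$. The law of $h$ has a smooth density on the space of matrices of class CI. This density is positive exactly on the non-degenerate matrices of norm less than some $\Delta'\ge4\Delta$.

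In both models the Hamiltonian is
$$
H=H_++V+\sum_{x\in\Z^2}(h_x-h^0),\qquad V=\sum_{x\in\Z^2}V_x .
$$
Here $V_x$ is of class CI and acts on the copies of $\fb$ at $x+\{0,1\}^2$. The $V_x$ are uniformly bounded, independent of each other and of the $h_x$, and identically distributed up to translation. They are otherwise arbitrary and may vanish.
\end{defn}

Almost every $h$ is non-degenerate, since the degenerate matrices form an algebraic set that is proper by Appendix \ref{app:smooth}. So the laws of Model B are dense in total variation among absolutely continuous laws, and they can be concentrated as near $h^0$ as we please.

Let $1_x$ be the projection onto the whole column at $x\in\Z^2$, including $\fa$. For an interval $I$ put
$$
\calC_I(x)=\E\sup_{|g|\le1}\big\|1_x\,(g\chi_I)(H)\,1_0\big\|,
$$
where the supremum is over Borel functions.

\begin{thm}\label{thm:main}
Let $H_b$ satisfy Assumption \ref{ass} and let $H$ be given by Model A or Model B.
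\begin{enumerate}
\item For every compact interval $I\subset(-\Delta,\Delta)\setminus\{0\}$ there are $C,c>0$ such that $\calC_I(x)\le Ce^{-c|x|^{1/5}}$.
\item Almost surely $H$ has pure point spectrum in $(-\Delta,\Delta)$, and $\Ker H=0$.
\item If $\nu\ne0$ and $0<\delta<\Delta$, then
$$
\sum_x|x|^2\,\calC_{[-\delta,\delta]}(x)=\infty,\qquad \lim_{\eps\downarrow0}\sum_x|x|^2\,\calC_{[\eps,\delta]}(x)=\infty .
$$
\end{enumerate}
\end{thm}

Since $\Gamma H\Gamma=-H$, it is enough to prove (1) at positive energies. Until Section \ref{sec:zero} we fix $E\in(0,\Delta)$. Constants may depend on $E$ and on the model. We also use the same model with $\Z^2$ replaced by a discrete torus. We write $\Lambda_\ell(x)=\{y:|y-x|\le\ell\}$.

\subsection{The surface as a network}
Write $H=H_1+\sum_xh_x$, so that $H_1$ vanishes on the copies of $\fa$. Let $\calL$ be $H_1-E$ on their orthogonal complement, and let $\Pi$ project onto the copies of $\fb$. Eliminating $\fa$ from $H-E$ leaves $\calL+\Sigma$, where $\Sigma$ is block diagonal with blocks
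$$
\Sigma_x=h_\fb+B^T(E-h_\fa)^{-1}B .
$$
The matrix $Z_x=(\Sigma_x+i)(\Sigma_x-i)^{-1}$ is symmetric and unitary of size $n=\dim\fb$. The next lemma, proved in Appendix \ref{app:smooth}, says that at non-zero energy the chiral symmetry puts no constraint on its phases.

\begin{lemma}\label{lem:smooth}
We can write $Z_x=O_x\zeta_xO_x^T$, with $O_x$ unitary and $\zeta_x\in\T^n$ diagonal, using independent auxiliary randomness at each site. The conditional density $\rho$ of $\zeta_x$ given $O_x$ is bounded below and is bounded in every $C^k$ norm. Moreover $\PP(\|(h_\fa-E)^{-1}\|>t)\le C/t$. These bounds are uniform in $O_x$ and locally uniform in $E\in(0,\Delta)$.
\end{lemma}

If $\psi$ is supported below the top layer, then $H_1\psi=H\psi=H_b\psi$. Hence
\begin{equation}\label{eq:gap}
\|H\psi\|\ge\Delta\|\psi\|\qquad\text{for such }\psi .
\end{equation}
It follows that $\|\psi\|\le C(\|\calL\psi\|+\|\Pi\psi\|)$ for all $\psi$ in the space on which $\calL$ acts. Taking imaginary parts gives $\|\Pi\psi\|^2\le\|\psi\|\,\|(\calL\pm i\Pi)\psi\|$. Therefore $G_0=(\calL-i\Pi)^{-1}$ is bounded, uniformly in $V$ and in the torus. The resolvent identity shows that $\Pi+2i\Pi G_0\Pi$ is unitary on the range of $\Pi$, and it is symmetric because $\calL$ is real. So
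$$
U=O^T(\Pi+2i\Pi G_0\Pi)O
$$
is a symmetric unitary. Its indices $j$ are called \emph{channels}. There are $n$ at each site, and $x_j$ denotes the site of $j$.

For a diagonal matrix $a$ with $\|a\|<1$ define
$$
D=(1-|a|^2)^{1/2},\qquad R=U(1-aU)^{-1},\qquad S=-\ol a+DRD=D^{-1}(U-\ol a)(1-aU)^{-1}D .
$$
Thus $a_j$ is the amplitude of a partial reflector on channel $j$, and $S$ is the scattering matrix seen from behind the reflectors, as for the voltage probes of \cite{Buttiker}. The matrix $S$ is symmetric. Its graph is obtained from the graph $\{(\alpha,\alpha'):\alpha'=U\alpha\}$ by applying in each channel the map
\begin{equation}\label{eq:mobius}
(\alpha_j,\alpha_j')\longmapsto D_j^{-1}\big(\alpha_j-a_j\alpha_j',\ \alpha_j'-\ol a_j\alpha_j\big).
\end{equation}
This map preserves $|\alpha_j|^2-|\alpha_j'|^2$, so $S$ is unitary.

To keep track of locality, put $A=OaO^T$, extended by zero, and
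$$
M(a)=(1-A)(\calL-i\Pi)-2iA .
$$
This operator is uniformly bounded and has range one. The product $M(a)G_0$ is block triangular with respect to $\Pi$, and inverting it gives
\begin{equation}\label{eq:Minv}
M(a)^{-1}=G_0\big[\Pi^\perp+O(1-aU)^{-1}O^*(\Pi+2iAG_0\Pi^\perp)\big],\qquad R=O^T\Pi(\calL+i\Pi)M(a)^{-1}O .
\end{equation}
Note that $(1-aU)^{-1}=1+aR$. The true surface is the case $a=\zeta$, where $M(\zeta)=(1-Z)(\calL+\Sigma)$. Schur's formula then reads
\begin{equation}\label{eq:schur}
(H-E)^{-1}=P\,M(\zeta)^{-1}(1-Z)\,P^T+(h_\fa-E)^{-1},\qquad P=1-(h_\fa-E)^{-1}B .
\end{equation}

\begin{lemma}\label{lem:wegner}
On a torus of side $L$, for $t\ge1$ and locally uniformly in $E$,
$$
\PP\big(\|M(\zeta)^{-1}\|>t\big)\le CL^2/t,\qquad \PP\big(\|(H-E)^{-1}\|>t\big)\le CL^2t^{-1/3}.
$$
\end{lemma}
\begin{proof}
For $0<\eps<1$ the Hermitian part of $2(1-(1-\eps)\zeta U)^{-1}-1$ is positive. Its $j$th diagonal entry is harmonic in $\zeta_j$ and equals $1$ at $\zeta_j=0$. The conditional density of $\zeta_j$ is bounded, so the expected trace is at most $CL^2$. An eigenvalue of $\zeta U$ within $\eps$ of $1$ contributes at least $1/(4\eps)$ to this trace. Markov's inequality and \eqref{eq:Minv} give the first bound. The second follows from \eqref{eq:schur} and Lemma \ref{lem:smooth}.
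\end{proof}

\subsection{Two superharmonic functions}
We work on a torus. For a real function $f$ on the sites, regarded as a diagonal matrix, put $S_f=e^fSe^{-f}$ and
$$
Q(f)=\frac12\sum_{j,k}|S_{jk}|^2|f(x_j)-f(x_k)|^2,\qquad W(f)=\log\det\frac{1+S_f^*S_f}{2}.
$$
We use the same formula for $Q(f)$ when $f$ is vector valued. The energy $Q$ is the one used in \cite{OAI}. The function $W$ is the log-determinant divergence \cite{Sra} between $e^{2f}$ and $S^*e^{2f}S$.

Since $|\det S_f|=1$, we have $W(f)=\sum\log\cosh\log s$, summed over the singular values $s$ of $S_f$. Together with $\log\det X\le\tr(X-1)$ this gives
\begin{equation}\label{eq:Wbounds}
\max\{0,\log(\|S_f\|/2)\}\le W(f)\le\sum_{j,k}|S_{jk}|^2\sinh^2\big(f(x_j)-f(x_k)\big).
\end{equation}
Also $S_{\eps f}^*S_{\eps f}=1+2\eps(S^*fS-f)+O(\eps^2)$, so $W(\eps f)/\eps^2\to Q(f)$ uniformly in $S$ as $\eps\to0$.

\begin{lemma}\label{lem:super}
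The functions $W(f)$ and $Q(f)$ are superharmonic in each $a_j$ on the unit disc.
\end{lemma}
\begin{proof}
It suffices to treat $W$. Adding a constant to $f$, we may suppose that $f(x_j)=0$. Let $S$ be the scattering matrix at $a_j=0$, and put $b=S_{jj}$ and $X=e^{2f}+S^*e^{2f}S$. Let $X_z$ be the same matrix as $X$, but formed at $a_j=z$. Define $Y\alpha=(\alpha_j,(S\alpha)_j)\in\C^2$.

By \eqref{eq:mobius}, the incoming vector for $a_j=z$ is a linear function of $\alpha$ with determinant $(1-zb)/\sqrt{1-|z|^2}$. Expressed in terms of $\alpha$, the quadratic form of $X_z$ has the matrix
$$
X+Y^*NY,\qquad N=\frac2{1-|z|^2}\begin{pmatrix}|z|^2&-z\\-\ol z&|z|^2\end{pmatrix}.
$$
Because $\ol S=S^*$, we have $SX^{-1}S^*=\ol{X^{-1}}$. Hence
$$
YX^{-1}Y^*=\begin{pmatrix}u&\mu\\ \ol\mu&u\end{pmatrix}
$$
has equal diagonal entries. This is where time-reversal symmetry is used. Expanding a $2\times2$ determinant,
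$$
\frac{\det X_z}{\det X}=\frac{1-|z|^2}{|1-zb|^2}\det\big(1+YX^{-1}Y^*N\big)=\frac{|1-2\ol\mu z|^2-(1-2u)^2|z|^2}{|1-zb|^2}.
$$
The left side is positive, so $1-2\ol\mu z$ has no zero in the disc. The logarithm of the right side is therefore a harmonic function plus $\log(1-|\xi|^2)$, where $\xi=(1-2u)z/(1-2\ol\mu z)$ is holomorphic. It is thus superharmonic.
\end{proof}

\subsection{Absorption and screening}
A site has \emph{absorption} $\eta$ if $|a_j|=e^{-\eta}$ on its channels. For small $\eta$, Lemma \ref{lem:smooth} shows that
$$
\rho_\eta(\zeta)=\sum_{|k|_1\le1/\eta}e^{\eta|k|_1}\widehat\rho(k)\zeta^k=\rho(\zeta)+O(\eta)
$$
is a probability density on $\T^n$. The \emph{$\eta$-network} has absorption $\eta$ everywhere. Its $V$ and $O$ keep their laws, and given these the phases of $a$ at different sites are independent with densities $\rho_\eta$. Its \emph{conductivity}, computed on $\Z^2$, is
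$$
\sigma(\eta)=\frac12\,\E\sum_{x_j=0}\sum_k|S_{jk}|^2|x_k|_2^2 .
$$

We call a quantity \emph{negligible} if it is $O(\eta^p)$ for every $p$, uniformly in the configuration. Put $w=\lceil\eta^{-2}\rceil$. All tori below have side between $4w$ and a fixed power of $1/\eta$, so a sum of negligible terms over sites is negligible.

To \emph{release} a site to absorption $\eta'<\eta$ is to replace each of its $a_j$, independently, by a point of the circle of radius $e^{-\eta'}$ chosen with the harmonic measure seen from $a_j$. This operation has two properties. First, by Lemma \ref{lem:super} it does not increase the expectation of $Q(f)$ or $W(f)$, provided $f$ is chosen beforehand. Second, it multiplies the Fourier coefficients of $\rho_\eta$ by $e^{-(\eta-\eta')|k|_1}$, so the new phase density differs negligibly from $\rho_{\eta'}$.

By \eqref{eq:mobius} we have $S_{jj}=(b-\ol a_j)/(1-a_jb)$, with $b$ independent of $a_j$. The average of $1-|S_{jj}|^2$ over a uniform phase of $a_j$ is therefore at most $1-|a_j|^2$. All our phase densities are bounded above and below. So after a deterministic set of sites has been released,
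\begin{equation}\label{eq:weak}
\E\sum_{k\ne j}|S_{jk}|^2\le C\eta'\qquad\text{for every released channel }j .
\end{equation}

\begin{lemma}\label{lem:local}
Suppose that every site has absorption at least $\eta^{24}$ and that the sites of $\Lambda_w(x)$ have absorption $\eta$. Then the rows and columns of $M(a)^{-1}$ and of $S$ at $x$ are negligible outside $\Lambda_{w/2}(x)$. Up to negligible errors they depend only on the variables in $\Lambda_w(x)$, and they are the same on $\Z^2$ and on every torus.
\end{lemma}
\begin{proof}
Let $M'$ be the operator of a system on $\Z^2$ with the same variables in $\Lambda_w(x)$ and absorption $\eta$ everywhere. By \eqref{eq:Minv}, $\|M'^{-1}\|\le C/\eta$. Conjugation by $e^{c\eta|\cdot-x|}$ changes $M'$ by $O(c\eta)$. For small $c$ the kernel of $M'^{-1}$ is therefore bounded by $C\eta^{-1}e^{-c\eta|y-x|}$.

Cut off $M'^{-1}1_x$ outside $\Lambda_{w/3}(x)$ and apply $M(a)$. The result is $1_x$ up to a negligible error, and $\|M(a)^{-1}\|\le C\eta^{-24}$. This proves the claim for columns. The adjoint gives it for rows, and \eqref{eq:Minv} gives it for $S$.
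\end{proof}

The exponential bound also shows that $\sigma(\eta)$ is finite. If no site of $\Lambda_w(x)$ has been released and all absorptions are at least $\eta^{24}$, then
\begin{equation}\label{eq:row}
\E\sum_{x_j=x}\ \sum_{x_k\in\Lambda_w(x)}|S_{jk}|^2|x_k-x|_2^2=2\sigma(\eta)+\text{negligible}.
\end{equation}

The next lemma is the source of localisation. It says that the flux across a released screen, sorted by the phase of a certain determinant, is spread uniformly over the circle, even though the phase itself may be sharply concentrated.

\begin{lemma}\label{lem:det}
Put $\eta'=\eta^{24}$ and fix a configuration $a^\circ$ with absorption at least $\eta'$ everywhere. Let $\calS=\{x:\big||x|-\ell\big|\le2w\}$, with $\ell>3w$, be an embedded square annulus whose sites have absorption $\eta$. Put
$$
\Phi=\sum_{x_j\in\calS,\ x_k\notin\calS}|S_{jk}(a^\circ)|^2 .
$$
Release $\calS$ to absorption $\eta'$, and let $\E'$ average over this release only. There is a random variable $\Theta$ of modulus one such that:
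\begin{enumerate}
\item $1-|\E'\Theta|\le\Phi+O(|\calS|\eta'/\eta)$, provided $|\calS|\eta'\le\eta$;
\item if $|x_j|<\ell-2w$ and $|x_k|>\ell+2w$, then $\E'[\Theta^p|S_{jk}|^2]$ is negligible, uniformly in $p\in\Z\setminus\{0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=e^{-\eta'}$, and let the $a_j$ with $x_j\in\calS$ vary in the closed polydisc of radius $t$. Write $U_j$ for the rows of $U$ and $e_j$ for those of the identity. Let $N(a)$ have rows $t^{-1}a_jU_j-te_j$ for $x_j\in\calS$, and rows $U_j-\ol{a_j^\circ}e_j$ otherwise. The function
$$
\Theta(a)=\frac{\det N(a)}{\det(1-aU)}
$$
is holomorphic on the polydisc, so $\E'\Theta=\Theta(a^\circ)$. On the distinguished boundary, $N(a)$ is $U-\ol a$ with the rows in $\calS$ multiplied by phases. Hence $|\Theta|=|\det S|=1$ there.

(1) We have $D^{-1}(1-aU)^{-1}D=D^{-2}(1+aS)$. So at $a=a^\circ$ the matrix $D^{-1}N(1-aU)^{-1}D$ has rows $S_j$ for $x_j\notin\calS$. For $x_j\in\calS$ its rows are
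$$
t^{-1}\big((1-\mu)a_jS_j-\mu e_j\big),\qquad \mu=\frac{t^2-e^{-2\eta}}{1-e^{-2\eta}}=1-O(\eta'/\eta).
$$
By Hadamard's inequality, replacing these rows by $-e_j$ changes the determinant by $O(|\calS|\eta'/\eta)$. What remains is, up to sign, the determinant of the block of $S$ outside $\calS$. By unitarity its squared modulus is $\det(1-T^*T)\ge1-\Phi$, where $T$ is the block of $S$ joining $\calS$ to its complement.

(2) Since $\ol U=U^{-1}$, we have $\ol R=(U-\ol a)^{-1}$. As $x_k\notin\calS$, on the distinguished boundary $\Theta\,\ol{R_{jk}}$ equals the holomorphic function
$$
\Psi=\frac{(\mathrm{adj}\,N)_{jk}}{\det(1-aU)} .
$$
The maximum principle gives $|\Psi|\le C/\eta'$ and $|\Theta|\le1$ on the polydisc. For $p\ge1$ the mean value property then gives
$$
\big|\E'[\Theta^p|R_{jk}|^2]\big|=\big|(\Theta^{p-1}\Psi R_{jk})(a^\circ)\big|\le C|R_{jk}(a^\circ)|/\eta' .
$$

Let $\psi$ be a column of $M(a^\circ)^{-1}$ at $x_j$. By the statement about rows in Lemma \ref{lem:local}, $\psi$ is negligible where $\big||x|-\ell\big|\le2$. Its restriction to $|x|\le\ell$ therefore solves the same equation up to a negligible error, and so differs negligibly from $\psi$. Thus $R_{jk}(a^\circ)=R_{kj}(a^\circ)$ is negligible. Finally, $S_{jk}=D_jD_kR_{jk}$, and the release does not affect $D_j$ or $D_k$. Negative $p$ follow by conjugation.
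\end{proof}

\subsection{The conductivity vanishes}
\begin{prop}\label{prop:step}
As $\eta\to0$ we have $\sigma(\eta^{24})\le\sigma(\eta)+O(\eta)$. Moreover, there is a numerical constant $C_0$ with the following property. Fix $K>1$ and $\beta\in(0,1)$, and let $\eta\to0$ with $\sigma=\sigma(\eta)$ bounded. Then
\begin{equation}\label{eq:step}
\sigma(\eta^{24})\le\sigma-\frac{\sigma}{K^4}\Big(1-C_0\beta\big(1+(\log K)^{-2}\big)-\frac{C_0\,\sigma}{\beta^2\log K}\Big)+O(\eta).
\end{equation}
\end{prop}
\begin{proof}
In this proof $C$ is a numerical constant, while the $O$ terms may depend on all fixed data. Every release is to $\eta'=\eta^{24}$. Put $r=w^5$. Take a torus of side $L\in[\eta'^{-5},2\eta'^{-5}]$ that is tiled by squares of side $2\lceil K^2r\rceil+6w+1$. Embed it in $\R^4$ by
$$
\iota(x)=\frac L{2\pi}\big(e^{2\pi ix^{(1)}/L},e^{2\pi ix^{(2)}/L}\big),\qquad |\iota(x)-\iota(y)|^2=|x-y|_2^2+O(|x-y|^4/L^2).
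$$
We apply \eqref{eq:row} at $\eta$ and at $\eta'$, and obtain
\begin{equation}\label{eq:total}
L^{-2}\,\E Q(\iota)=\begin{cases}\sigma(\eta)+O(\eta)&\text{in the $\eta$-network},\\ \sigma(\eta')+O(\eta)&\text{when all sites are released.}\end{cases}
\end{equation}
The first assertion now follows from Lemma \ref{lem:super}.

To prove \eqref{eq:step}, we start from the $\eta$-network with voltage $\varphi=\iota$ and treat the tiles one at a time. In coordinates centred on the current tile, define an island, a moat and a screen by
$$
\calB=\{|x|\le r\},\qquad \calM=\{r<|x|\le K^2r\},\qquad \calS=\{\big||x|-Kr\big|\le2w\}\subset\calM .
$$
We shall release $\calM$, and on a suitable event we shall make the voltage constant on $\calB$. The earlier operations took place at distance more than $w$ from $\calB\cup\calM$, so \eqref{eq:row} still holds on this set.

Let $u$ be the function of $|x|$ that equals $1$ on $\calB$, vanishes for $|x|\ge r\min\{2,\sqrt K\}$, and is linear in between. Put
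$$
\chi=u\,(\iota-\iota(0)),\qquad c_K=1+(\log K)^{-2}.
$$
On the tile $\varphi=\iota$, and both $\chi$ and $\varphi-\chi$ have Lipschitz constant at most $Cc_K^{1/2}$ there. So before the release \eqref{eq:row} gives
\begin{equation}\label{eq:cost}
\E Q(\chi)\le Cc_K\sigma r^2+O(\eta),\qquad \E Q(\varphi-\chi)\le\E Q(\varphi)+Cc_K\sigma r^2+O(\eta).
\end{equation}

\emph{Step 1: isolating the screen.} Define
$$
f(x)=\min\Big\{1,\ 2\Big(1-\frac{|\log(|x|/(Kr))|}{\log K}\Big)_+\Big\}.
$$
This function vanishes outside $\calM$, and for small $\eta$ it equals $1$ on $\calS$. By \eqref{eq:row},
$$
\E Q(f)\le C\sigma\sum_{x\in\calM}\frac1{|x|^2\log^2K}+O(\eta)\le\frac{C\sigma}{\log K}+O(\eta).
$$
Here we use that the surface is two-dimensional. Now release $\calM\setminus\calS$, and let $\Phi$ be as in Lemma \ref{lem:det}. The pairs with $x_k\notin\calM$ contribute at most $Q(f)$ to $\Phi$. By \eqref{eq:weak}, the other pairs contribute $O(r^2\eta')$ in expectation. Hence
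$$
\E\Phi\le C\sigma/\log K+O(\eta).
$$

\emph{Step 2: choosing the voltage.} Release $\calS$, and let $\Theta$ be given by Lemma \ref{lem:det}. Let $\omega\in\T$ be the phase of $\E'\Theta$, with $\omega=1$ if $\E'\Theta=0$. Fix a smooth function $\vartheta:\T\to[0,1]$ of mean $\beta$ that equals $1$ where $|z-1|\le\beta$. With fresh randomness, choose an event $\calE$ of conditional probability $\vartheta(\ol\omega\Theta)$. The new voltage is $\varphi-1_\calE\chi$.

Since $\E'|\Theta-\omega|^2=2(1-|\E'\Theta|)$, Chebyshev's inequality gives
\begin{equation}\label{eq:prob}
\PP(\calE^c)\le\frac{C\sigma}{\beta^2\log K}+O(\eta).
\end{equation}
Expanding $\vartheta$ in its Fourier series and using Lemma \ref{lem:det}(2), we also find that
\begin{equation}\label{eq:cross}
\E'\big[(\vartheta(\ol\omega\Theta)-\beta)|S_{jk}|^2\big]\ \text{is negligible for }x_j\in\supp\chi,\ x_k\notin\calB\cup\calM .
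\end{equation}

\emph{Step 3: the gain.} Energies are now computed after the release of $\calM$. Put $X=Q(\varphi-\chi)-Q(\varphi)$. Then
\begin{equation}\label{eq:split}
Q(\varphi-1_\calE\chi)=(1-\beta)Q(\varphi)+\beta Q(\varphi-\chi)+(1_\calE-\beta)X .
\end{equation}
By Lemma \ref{lem:super} and \eqref{eq:cost}, the expectation of the first two terms exceeds the previous expected energy by at most $C\beta c_K\sigma r^2+O(\eta)$.

Only pairs with an endpoint in $\supp\chi$ contribute to $X$, and they are of three kinds.
\begin{itemize}
\item Pairs whose other endpoint lies outside $\calB\cup\calM$ contribute negligibly to $\E[(1_\calE-\beta)X]$, by \eqref{eq:cross}.
\item Pairs inside $\calB\cup\calM$ with an endpoint in $\calM$ contribute $O(r^4\eta')=O(r^2\eta)$, by \eqref{eq:weak}.
\item Pairs inside $\calB$ contribute exactly $-Q_\calB$ to $X$, where $Q_\calB$ is the part of $Q(\iota)$ that comes from these pairs.
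\end{itemize}
Since $Q_\calB\le Q(\chi)$, Lemma \ref{lem:super} and \eqref{eq:cost} give
$$
\E[(1_\calE-\beta)X]\le-\E[1_\calE Q_\calB]+C\beta c_K\sigma r^2+O(r^2\eta).
$$

To bound the main term, define in the initial $\eta$-network
$$
Y=\frac12\sum_{|x_j|\le r-w}\ \sum_{x_k\in\Lambda_w(x_j)}|S_{jk}|^2|\iota(x_j)-\iota(x_k)|^2 .
$$
By Lemma \ref{lem:local} we have $Q_\calB\ge Y$ up to a negligible error, and $\E Y=4r^2(\sigma+O(\eta))$. The same lemma shows that resampling the variables at one site changes $Y$ by $O(w^4)$, and that the change is negligible unless the site lies in $\calB$. The Efron--Stein inequality gives $(\mathrm{Var}\,Y)^{1/2}=O(rw^4)=O(r^2\eta)$. Therefore
$$
\E[1_\calE Q_\calB]\ge4r^2\sigma\,\PP(\calE)-O(r^2\eta).
$$
By \eqref{eq:split}, treating one tile lowers the expected energy by at least
$$
4r^2\sigma\big(\PP(\calE)-C\beta c_K\big)-O(r^2\eta).
$$

\emph{Step 4: summing over tiles.} There are $L^2(1+O(\eta))/(4K^4r^2)$ tiles. After treating them all, release every remaining site. By \eqref{eq:total}, \eqref{eq:prob} and Lemma \ref{lem:super}, $L^{-2}\E Q(\varphi)$ is at most the right side of \eqref{eq:step}.

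The final voltage satisfies $|\varphi-\iota|\le Cr$. So \eqref{eq:weak} gives $L^{-2}\E Q(\varphi-\iota)=O(r^2\eta')=O(\eta^4)$. Now use
$$
Q(\iota)\le(1+\eta)Q(\varphi)+(1+\eta^{-1})Q(\varphi-\iota)
$$
and \eqref{eq:total}.
\end{proof}

\begin{cor}\label{cor:rate}
Let $\eta_0$ be small and put $\eta_{k+1}=\eta_k^{24}$. Then $\sigma(\eta_k)\log^2(1/\eta_k)\to0$.
\end{cor}
\begin{proof}
By the first assertion of Proposition \ref{prop:step}, the sequence $\sigma_k=\sigma(\eta_k)$ is bounded. Choose $\beta$ small and then $K$ large, so that the bracket in \eqref{eq:step} is at least $1/2$ for every $k$. It follows that $\sigma_k\to0$.

Next choose $K$ close to $1$, and then $\beta$ small. Since $\sigma_k\to0$, the inequality \eqref{eq:step} gives $\sigma_{k+1}\le24^{-3}\sigma_k+O(\eta_k)$ for large $k$. Hence $\sigma_k=O(24^{-3k})$, whereas $\log^2(1/\eta_k)=O(24^{2k})$.
\end{proof}

\subsection{From conductivity to localisation}
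Let $H^{x,L}$ be the Hamiltonian on the torus of side $2L+1$ built from the variables in $\Lambda_L(x)$. Let $1_\partial$ project onto the columns $y$ with $L-2\le|y-x|\le L-1$. Define
$$
F(x,L,E)=\big\|1_\partial\,(H^{x,L}-E)^{-1}1_{\Lambda_{L/4}(x)}\big\| .
$$

\begin{prop}\label{prop:initial}
For every $E\in(0,\Delta)$ we have $\liminf_{L\to\infty}\PP\big(F(0,L,E)>\frac12L^{-12}\big)=0$.
\end{prop}
\begin{proof}
Take $\eta=\eta_k$, $L=\lceil\eta^{-3}\rceil$ and $\kappa=50\log L$. Let $f$ vanish for $|x|\le L/3$, equal $\kappa$ for $|x|\ge2L/3$, and be linear in $|x|$ in between. In the $\eta$-network, \eqref{eq:Wbounds}, Lemma \ref{lem:local} and \eqref{eq:row} give
$$
\E W(f)\le C\sigma(\eta)\kappa^2+O(\eta).
$$
This tends to zero by Corollary \ref{cor:rate}.

Release all sites to absorption $L^{-25}$. By Lemma \ref{lem:super} and \eqref{eq:Wbounds}, $\|S_f\|\le2e$ with probability tending to one. On this event the block of $S$ from $\{|x|\le L/3\}$ to $\{|x|\ge2L/3\}$ is $O(L^{-50})$, so the same block of $R$ is $O(L^{-25})$. The kernel of $G_0$ decays exponentially at a fixed rate, by the conjugation used in Lemma \ref{lem:local}. Hence \eqref{eq:Minv} gives
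$$
\|1_\partial M(a)^{-1}1_{\Lambda_{L/4}(0)}\|=O(L^{-25}).
$$

Given $O$, the joint law of the phases is within $O(L^{-23})$ in total variation of the law of the true phases $\zeta$. We may therefore suppose that $a=\exp(-L^{-25})\zeta$. By Lemmas \ref{lem:smooth} and \ref{lem:wegner}, with probability $1-O(1/L)$ the operator $M(\zeta)^{-1}$ and all the matrices $(h_\fa-E)^{-1}$ have norm at most $L^3$. In that case $\|M(\zeta)^{-1}-M(a)^{-1}\|=O(L^{-19})$, and \eqref{eq:schur} gives $F(0,L,E)=O(L^{-13})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and of the pure point statement]
Part (1) follows from Proposition \ref{prop:initial} and Lemma \ref{lem:wegner} by Appendix \ref{app:msa}. Let $I$ be as in (1) and let $\psi$ be a basis vector. Then almost surely
$$
\sum_x\sup_t\|1_xe^{-itH}\chi_I(H)\psi\|<\infty .
$$

Choose $g\in C_c(-\Delta,\Delta)$ equal to $1$ on $I$. A polynomial in $H$ has the same rows as that polynomial in $H_b$ at large depth, and $g(H_b)=0$. Polynomial approximation therefore shows that the part of $\chi_I(H)$ below depth $\ell$ tends to zero in norm as $\ell\to\infty$.

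The orbit of $\chi_I(H)\psi$ is thus precompact, so this vector lies in the pure point subspace. Countably many intervals $I$ cover all of $(-\Delta,\Delta)$ except one point.
\end{proof}

\subsection{The index and zero energy}\label{sec:zero}
\begin{lemma}\label{lem:kernel}
Almost surely $\Ker H=0$.
\end{lemma}
\begin{proof}
The kernel is invariant under $\Gamma$ and under complex conjugation, so we need only consider zero modes with $\Gamma\psi=\psi$. On an orbital $o$ such a vector has the form $\psi_o(1,i)^T$.

Let $o$ be an orbital in a copy of $\fb\oplus\fa$. Let $v$ be the random coefficient of $\tau_3$ in its on-site term, and fix all the other variables. In both models $v$ has an absolutely continuous conditional law. If $\psi$ and $\psi'$ are such zero modes for the values $v$ and $v'$, then the symmetry of $H$ gives
$$
0=\psi'^T\big(H(v)-H(v')\big)\psi=2(v-v')\psi'_o\psi_o .
$$
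So at most one value of $v$ admits a zero mode with $\psi_o\ne0$. Almost surely every zero mode is therefore supported below the top layer, and it vanishes by \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $g$ be smooth with compact support in the gap. By the Helffer--Sj\"ostrand formula and $g(H_b)=0$, the matrix elements of $g(H)$ decay faster than any power of the horizontal distance and of both depths, uniformly in the disorder. In particular $\tr(1_x\chi_{[-\delta,\delta]}(H)1_x)\le C$.

For $0<\eps<\delta$, choose a smooth odd real function $\phi$ with $\phi=1$ on $[\eps,\infty)$, and put $g=(1+e^{-i\pi\phi})/2$. Then
$$
P=\tfrac12\big(1+e^{-i\pi\phi(H)}\Gamma\big)=\tfrac12(1-\Gamma)+g(H)\Gamma
$$
is a projection. Let $X_1,X_2$ be the horizontal position operators and $\partial_l=i[\,\cdot\,,X_l]$. The Chern number of $P$ is
$$
\mathrm{Ch}(P)=2\pi i\,\E\tr\big(1_0P[\partial_1P,\partial_2P]1_0\big).
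$$
It is constant along the linear path that switches off $V$ and all the $h_x-h^0$. At the end of this path the impurity orbitals of Model A are decoupled and contribute nothing. For $H_+$, the bulk-boundary theorem for chiral systems states that $\mathrm{Ch}(P)=\pm\nu$ \cite[Proposition 4.3.2 and Section 5.5]{PSB}.

We apply the Cauchy--Schwarz inequality, and then the inequality $\|T\|_2^2\le\|T\|_1\|T\|$ for Schatten norms. This gives
\begin{equation}\label{eq:lower}
|\nu|\le2\pi\sum_x|x|_2^2\,\E\|1_xg(H)1_0\|_2^2\le C\sum_x|x|^2\,\calC_{[-\eps,\eps]}(x),
\end{equation}
with $C$ independent of $\eps$. By Lemma \ref{lem:kernel} and the trace bound,
$$
\calC_{[-\eps,\eps]}(x)\le\E\|\chi_{[-\eps,\eps]}(H)1_0\|_2\to0\qquad(\eps\to0).
$$
If $\sum_x|x|^2\calC_{[-\delta,\delta]}(x)$ were finite, dominated convergence would contradict \eqref{eq:lower}. This proves the first claim. Chiral symmetry gives $\calC_{[-\delta,\delta]}\le2\calC_{[\eps,\delta]}+\calC_{[-\eps,\eps]}$, so the second claim follows by monotone convergence.
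\end{proof}

\section{Applications}\label{sec:app}
\subsection{Superconductor models}
\begin{example}[A surface with statistical symmetries]
Take the bulk of Section \ref{sec:example}, which has $|\nu|=2$, and Model A with $V=0$. Every energy in the gap belongs to the spectrum of $H$, because there are impurities with arbitrarily weak coupling and with level arbitrarily close to that energy.

The law of $H$ is invariant under all surface translations. It is also invariant under the quarter turn, which acts internally by $i\sigma_2$, and under the diagonal mirror, which acts by $\sigma_1\otimes\tau_3$ and reverses $\Gamma$. Nevertheless, for every $\lambda>0$ the gap is filled with pure point spectrum, and zero is its only delocalised energy. The same conclusion holds after adding any bounded independent pairing or hopping disorder $V$ in the top layer.
\end{example}

\begin{example}[Planar $d$-wave superconductors]
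Replace $H_+$ by any periodic finite range operator of class CI on $\Z^2$, gapped or not, and use Model A with any $\Delta>0$. There are no layers below the top one, so \eqref{eq:gap} is vacuous. The proofs of parts (1) and (2) of Theorem \ref{thm:main} use the bulk gap only to control those layers. Hence all quasiparticles with $0<|E|<\Delta$ are localised.
\end{example}

\subsection{Insulators with even time-reversal symmetry}
\begin{cor}
Let $H_b$ be a translation invariant real symmetric operator of range one on $\ell^2(\Z^3;\C^n)$ with no spectrum in $(-\Delta,\Delta)$. Give each basis state of the top layer a potential $v$, and join it by a hopping $\sqrt s$ to a new state of energy $\eps$. Let these variables be independent, with fixed densities in $C^\infty(\R)$ that are positive exactly on $(-\lambda,\lambda)$, $(0,\lambda^2)$ and $(-\Delta,\Delta)$. Then the spectrum in $(-\Delta,\Delta)$ is almost surely pure point, and Theorem \ref{thm:main}(1) holds for every compact interval $I\subset(-\Delta,\Delta)$.
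\end{cor}
\begin{proof}
The proof of localisation uses the chiral structure and the condition $E\ne0$ only in Lemma \ref{lem:smooth}. Here $\Sigma$ is diagonal with entries $v+s/(E-\eps)$. This is a surjective submersion onto $\R\cup\{\infty\}$: we vary $v$ when $\eps\ne E$, and vary $\eps$ when $\eps=E$. So the conclusion of Lemma \ref{lem:smooth} holds for every $E$ in the gap, by Lemma \ref{lem:push}.
\end{proof}

This applies to the spinless topological crystalline insulators of \cite{Fu}. Their surface states are therefore not protected by a crystal symmetry that holds only on average.

\begin{remark}
We have not shown that zero energy is localised when $\nu=0$, and we obtain no exponent for the divergence in Theorem \ref{thm:main}(3). Lemma \ref{lem:super} needs an even time-reversal symmetry, so our results say nothing about spectrum-wide criticality in classes AIII and DIII.
\end{remark}

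\appendix
\section{Multiscale analysis}\label{app:msa}
We deduce Theorem \ref{thm:main}(1) from Lemma \ref{lem:wegner} and Proposition \ref{prop:initial}. The method is standard \cite{FS,GK,ETV}. We include it because our columns are infinite-dimensional.

Let $H'$ be the Hamiltonian on $\Z^2$, or on a larger torus containing $\Lambda_L(x)$. Applying $(H^{x,L}-E)^{-1}(H'-E)$ to $1_{\Lambda_{L-2}(x)}\psi$ gives
\begin{equation}\label{eq:gri}
\|1_{\Lambda_{L/4}(x)}\psi\|\le CF(x,L,E)\|1_\partial\psi\|+\|(H^{x,L}-E)^{-1}\|\,\|1_{\Lambda_L(x)}(H'-E)\psi\| .
\end{equation}

\subsection{Fixed energy}
Fix $E_0\in(0,\Delta)$, and put $L_k=20^kL_0$ and $\eps_k=L_0^{-12\cdot2^k}$. Let $p_k$ be the supremum of $\PP(F(0,L_k,E)>\eps_k)$ over $E$ in a compact neighbourhood $I_0$ of $E_0$. By Proposition \ref{prop:initial}, Lemma \ref{lem:wegner} and the resolvent identity, we can make $L_0$ arbitrarily large and $p_0$ arbitrarily small, choosing $I_0$ last.

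On the torus of side $2L_{k+1}+1$, choose a bounded number of centres whose squares of radius $L_k/4$ cover the torus. Call a centre $x$ bad if $F(x,L_k,E)>\eps_k$. Centres at distance more than $2L_k$ give independent events. So, outside an event of probability $Cp_k^2+CL_{k+1}^2\eps_k^{1/3}$, any two bad centres are within $2L_k$ of each other and the resolvent has norm at most $1/\eps_k$.

The block of the resolvent that defines $F(0,L_{k+1},E)$ is covered by boundedly many blocks between small squares whose centres are at distance at least $14L_k$. For each such pair, one of the two centres has no bad centre within distance $4L_k$. Starting from that end, we can apply \eqref{eq:gri} four times with vanishing last term. This gives
$$
F(0,L_{k+1},E)\le C\eps_k^4/\eps_k\le\eps_{k+1}.
$$
Hence $p_{k+1}\le Cp_k^2+CL_{k+1}^2\eps_k^{1/3}$. For suitable $L_0$, induction gives $p_k\le(2C)^{-1}2^{-2^k}$.

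\subsection{Dynamics}
Suppose that $2L_k<|x-y|\le2L_{k+1}$, and put $L=L_k$ and $\eps=2^{-2^{k-1}}$. Divide $I_0$ into $O(1/\eps)$ intervals $J$ of length at most $\eps$, and pick $E_J\in J$. With probability $1-O(\eps)$, all the numbers $F(x,L,E_J)$ and $F(y,L,E_J)$ are at most $\eps$.

By \eqref{eq:gap}, the spectral subspace of $H^{x,L}$ for $(-\Delta,\Delta)$ has dimension $O(L^2)$. Condition on $H^{x,L}$, and apply Lemma \ref{lem:wegner} to the independent operator $H^{y,L}$ at each eigenvalue near $I_0$. With probability $1-O(L^4\eps^{1/12})$, every $E_J$ is then at distance at least $\eps^{1/4}$ from the spectrum of one of the two operators. Assign $J$ to $x$ or to $y$ accordingly. This splits $I_0$ into two sets $I_x$ and $I_y$.

If $J$ is assigned to $x$, then \eqref{eq:gri} gives $\|1_x\chi_J(H)\|\le C\eps+\eps^{3/4}$. Summing squares gives $\|1_x\chi_{I_x}(H)\|\le C\eps^{1/4}$, and likewise for $y$. Therefore
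$$
\|1_x(g\chi_{I_0})(H)1_y\|\le C\eps^{1/4}\qquad\text{for all }|g|\le1 .
$$
It follows that $\calC_{I_0}(x-y)\le CL^4\eps^{1/12}$. Since $\log2/\log20>1/5$, this is the required bound on $I_0$. Compactness extends it to $I$.

\section{Smoothness of the reflection matrices}\label{app:smooth}
Let $\mathcal N$ be either $\T^n$ or the manifold of symmetric unitary $n\times n$ matrices, with its invariant volume.

\begin{lemma}\label{lem:push}
Let $\Omega$ be a bounded open semialgebraic subset of a Euclidean space, and let $\mu$ be a smooth density on that space which is positive exactly on $\Omega$. Let $Z_E:\Omega\to\mathcal N$ be surjective submersions, jointly smooth and semialgebraic for $E$ in a compact interval. Then $(Z_E)_*\mu$ has a density that is bounded below and bounded in every $C^k$ norm, uniformly in $E$.
\end{lemma}
\begin{proof}
Take finitely many volume preserving algebraic vector fields that span the tangent spaces of $\mathcal N$. Lift them to $\Omega$ by the pseudo-inverse of $dZ_E$. The lifts are smooth and semialgebraic. By the \L ojasiewicz inequality \cite[Section 2.6]{BoCoRoy}, they and their derivatives grow at most polynomially in $1/\mathrm{dist}(\cdot,\partial\Omega)$.

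The density $\mu$ vanishes to infinite order on $\partial\Omega$, so we may integrate by parts any number of times. Hence all derivatives of $(Z_E)_*\mu$ are measures of uniformly bounded variation, which gives the $C^k$ bounds. The density is positive because $Z_E$ is a surjective submersion. Weak continuity in $E$ and the $C^1$ bound make it jointly continuous, so the lower bound is uniform.
\end{proof}

We now prove Lemma \ref{lem:smooth}. In both models $Z$ will be a rational function of $E$ and the parameters, without poles on the parameter domain. So we must check that it is a surjective submersion.

\subsection{Model A}
The matrix $\Sigma$ is diagonal, and we take $O=1$. On one orbital its two entries are
$$
\Sigma_1=v+\frac{s_+}{E-\eps_+}+\frac{s_-}{E+\eps_-},\qquad \Sigma_2=-v+\frac{s_+}{E+\eps_+}+\frac{s_-}{E-\eps_-},
$$
regarded as points of $\R\cup\{\infty\}$.

If neither level equals $E$, then the derivatives in $v$ and $s_+$ are independent, because
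$$
\partial_{s_+}(\Sigma_1+\Sigma_2)=\frac{2E}{E^2-\eps_+^2}\ne0 .
$$
If exactly one level equals $E$, we use that level and $v$. If both equal $E$, we use the two levels. So the map is a submersion.

For surjectivity, fix a target $(\kappa_1,\kappa_2)$. Choose a small $v$ such that $\kappa_+=\kappa_1-v$ and $\kappa_-=\kappa_2+v$ are non-zero. For small $t>0$, define $\eps_\pm$ and $s_\pm$ by
\begin{equation}\label{eq:solve}
\frac{E+\eps_\pm}{E-\eps_\pm}=\frac{\kappa_\pm-t}t,\qquad s_\pm=t(E+\eps_\pm).
\end{equation}
These values give the target. They are admissible for small $t$, since $\eps_\pm\to E$ and $s_\pm\to0$. The bound on $(h_\fa-E)^{-1}$ holds because the levels have bounded densities.

\subsection{Model B}
We work with real vectors, on which $J=i\Gamma$ is a complex structure. The matrices of class CI are then exactly the real parts of complex symmetric bilinear forms.

For non-degenerate $h$, the space
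$$
\mathcal U=\{(u,y)\in\fb\oplus\fa:Bu+(h_\fa-E)y=0\}
$$
has dimension $n$, and the map $(u,y)\mapsto(u,h_\fb u+B^Ty)$ is injective on it. Its image is a Lagrangian subspace, which is the graph of $\Sigma$ when $\Sigma$ is finite. The matrix $Z$ is the Cayley transform of this subspace, so it has no poles.

Tangent vectors to the Lagrangian Grassmannian at this subspace are symmetric forms on $\mathcal U$. Differentiating the defining equations shows that a variation $\dot h$ produces the form $\dot h|_{\mathcal U}$. Suppose that $\psi=(u,y)$ and $J\psi$ both lie in $\mathcal U$. Since $hJ=-Jh$, the $\fa$ component of $h\psi$ equals both $Ey$ and $-Ey$. As $E\ne0$ we get $y=0$, then $Bu=0$, and so $\psi=0$. A real basis of $\mathcal U$ is therefore linearly independent over $\C$. It follows that every real symmetric form on $\mathcal U$ extends to a matrix of class CI, and so $Z$ is a submersion.

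For surjectivity, reserve $2n$ orbitals of $\fa$. Give the remaining orbitals distinct levels in $(2\Delta,3\Delta)$ and small non-zero couplings to $\fb$. Subtract their finite contribution from the target, and write what remains as $\sum_{i=1}^n\kappa_ie_ie_i^T$, with $(e_i)$ a real orthonormal basis and $\kappa_i\in\R\cup\{\infty\}$.

For each $i$, regard $(e_i,Je_i)$ as an orbital and attach two of the reserved orbitals to it as in Model A. Use \eqref{eq:solve} with target $(\kappa_i,0)$, and add the resulting terms over $i$. The matrix $h$ so obtained has the desired image, and it has norm less than $4\Delta$ if the couplings and potentials are small. Its $B$ is injective, since the $e_i$ span $\fb$.

A level in \eqref{eq:solve} equals $E$ only when the corresponding $\kappa_\pm$ is infinite. Otherwise it varies with $t$. We can therefore choose the values of $t$ so that levels belonging to different $i$ coincide only at $E$. The eigenvectors of $h_\fa$ at $E$ couple to distinct $e_i$. Those at any other positive reserved level couple to $e_i$ or $Je_i$ for a single $i$. In each case the coupling vectors are independent, and negative levels follow by applying $J$. So $h$ is non-degenerate.

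By Lemma \ref{lem:push}, $Z$ has a smooth positive density $\varrho$. Choose a unitary $O'$ with density $\varrho(O'O'^T)$ relative to Haar measure, so that $O'O'^T$ has the law of $Z$. Let $\theta$ be independent and uniform in $[0,2\pi)^n$, and put
$$
O=O'e^{-i\theta/2},\qquad \zeta=e^{i\theta}.
$$
Then $Z=O\zeta O^T$. The conditional density of $\zeta$ given $O$ is proportional to $\varrho(O\zeta O^T)$, and so it has the required bounds.

Finally, the eigenvalues of $h_\fa$ scale linearly along rays in the space of matrices. Since $E\ne0$, the set of radii at which one of them is within $1/t$ of $E$ has length $O(1/t)$ inside the bounded support. Integrating in polar coordinates gives the bound on $(h_\fa-E)^{-1}$. \qed

\begin{thebibliography}{99}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan. Scaling theory of localization: absence of quantum diffusion in two dimensions. \emph{Phys. Rev. Lett.}, \textbf{42}:673--676, 1979.

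\bibitem{Altland} A. Altland, P. W. Brouwer, J. Dieplinger, M. S. Foster, M. Moreno-Gonzalez and L. Trifunovic. Fragility of surface states in non-Wigner-Dyson topological insulators. \emph{Phys. Rev. X}, \textbf{14}:011057, 2024.

\bibitem{BoCoRoy} J. Bochnak, M. Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BCR} C. Bourne, A. L. Carey and A. Rennie. A non-commutative framework for topological insulators. \emph{Rev. Math. Phys.}, \textbf{28}:1650004, 2016.

\bibitem{BKR} C. Bourne, J. Kellendonk and A. Rennie. The $K$-theoretic bulk-edge correspondence for topological insulators. \emph{Ann. Henri Poincar\'e}, \textbf{18}:1833--1866, 2017.

\bibitem{Buttiker} M. B\"uttiker. Role of quantum coherence in series resistors. \emph{Phys. Rev. B}, \textbf{33}:3020--3026, 1986.

\bibitem{Review} \emph{Disordered Dirac-Weyl fermions}. Review article, arXiv:2612.27341, 2026.

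\bibitem{ETV} A. Elgart, M. Tautenhahn and I. Veseli\'c. Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method. \emph{Ann. Henri Poincar\'e}, \textbf{12}:1571--1599, 2011.

\bibitem{FS} J. Fr\"ohlich and T. Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.}, \textbf{88}:151--184, 1983.

\bibitem{Fu} L. Fu. Topological crystalline insulators. \emph{Phys. Rev. Lett.}, \textbf{106}:106802, 2011.

\bibitem{GK} F. Germinet and A. Klein. Bootstrap multiscale analysis and localization in random media. \emph{Comm. Math. Phys.}, \textbf{222}:415--448, 2001.

\bibitem{GLF} S. A. A. Ghorashi, Y. Liao and M. S. Foster. Critical percolation without fine-tuning on the surface of a topological superconductor. \emph{Phys. Rev. Lett.}, \textbf{121}:016802, 2018.

\bibitem{KF} J. F. Karcher and M. S. Foster. How spectrum-wide quantum criticality protects surface states of topological superconductors from Anderson localization: quantum Hall plateau transitions (almost) all the way down. \emph{Ann. Physics}, \textbf{435}:168439, 2021.

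\bibitem{Kubota} Y. Kubota. Controlled topological phases and bulk-edge correspondence. \emph{Comm. Math. Phys.}, \textbf{349}:493--525, 2017.

\bibitem{OAI} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math, 2026.

\bibitem{PSB} E. Prodan and H. Schulz-Baldes. \emph{Bulk and Boundary Invariants for Complex Topological Insulators: From $K$-Theory to Physics}. Springer, 2016.

\bibitem{SKF} B. Sbierski, J. F. Karcher and M. S. Foster. Spectrum-wide quantum criticality at the surface of class AIII topological phases: an ``energy stack'' of integer quantum Hall plateau transitions. \emph{Phys. Rev. X}, \textbf{10}:021025, 2020.

\bibitem{SRFL} A. P. Schnyder, S. Ryu, A. Furusaki and A. W. W. Ludwig. Classification of topological insulators and superconductors in three spatial dimensions. \emph{Phys. Rev. B}, \textbf{78}:195125, 2008.

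\bibitem{SRL} A. P. Schnyder, S. Ryu and A. W. W. Ludwig. Lattice model of a three-dimensional topological singlet superconductor with time-reversal symmetry. \emph{Phys. Rev. Lett.}, \textbf{102}:196804, 2009.

\bibitem{Sra} S. Sra. Positive definite matrices and the S-divergence. \emph{Proc. Amer. Math. Soc.}, \textbf{144}:2787--2797, 2016.
\end{thebibliography}
\end{document}
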